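\documentclass[10pt,a4paper]{amsart}

\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\title[Second variation of action]{On the second variation of action and minimal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hvol}{h_{\mathrm{vol}}}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\begin{document}

\begin{abstract}
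We compute the second variation of the periods of an Anosov Reeb flow and prove that its Liouville average is an indefinite quadratic form. It follows that no Anosov Reeb flow, in any dimension, is a local minimum of topological entropy at fixed contact volume. In particular, the entropy inequalities of Katok and of Besson, Courtois and Gallot fail for reversible Finsler metrics with the Holmes--Thompson volume, arbitrarily near every closed locally symmetric space of negative curvature. On surfaces the optimal reversible constant lies between $5.09$ and $5.90$, against $2\pi$ for Riemannian metrics.
\end{abstract}

\maketitle

\section{Introduction}

How does the volume of a contact form constrain the periods of its Reeb flow? For Anosov Reeb flows in dimension three, Bechara Senior, Hryniewicz and Salom\~ao~\cite{BHS} obtained inequalities between these quantities by reading action as linking with the Liouville measure, and then approximating this measure by periodic orbits with Sigmund's theorem~\cite{sigmund}. Here we study, in all dimensions, how the same Liouville averages of periods vary to second order. The second variation takes both signs. This gives a negative answer to the question whether locally symmetric metrics of negative curvature minimise normalised entropy among Finsler metrics, a question studied by Verovic~\cite{verovic} and left open by Abbondandolo, Alves, Sa\u{g}lam and Schlenk~\cite{AASS}.

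The main result is Theorem~\ref{thm_main}, and its application to Finsler metrics is Corollary~\ref{cor_finsler}. Both are proved in section~\ref{sec_main}. They rest on the Second Variation Lemma (Lemma~\ref{lem_second}), proved in section~\ref{sec_second}. Earlier work is reviewed in subsection~\ref{ssec_discussion}. Section~\ref{sec_surfaces} treats surfaces, where the failure can be measured (Theorem~\ref{thm_surfaces}) and the counterexamples can be written down (Proposition~\ref{prop_differentials}).

\subsection{Set-up and main results}

Throughout, $M$ is a closed connected manifold of dimension $2n-1\geq3$, and $\lambda$ is a smooth contact form on $M$ with Reeb vector field $X$, Reeb flow $\phi^t$ and contact structure $\xi=\ker\lambda$. We write
\[
\vol(\lambda)=\int_M\lambda\wedge(d\lambda)^{n-1},
\]
and denote by $\mu_\lambda$ the Liouville probability measure.

We call $\lambda$ \emph{Anosov} if $\phi^t$ is an Anosov flow. In that case $\xi=E^u\oplus E^s$, and both summands are Lagrangian for $d\lambda$. The flow is mixing, $\mu_\lambda$ is ergodic, and there is a unique measure of maximal entropy $m$, which is ergodic and has full support; see~\cite{FH}. A \emph{reversal} of $\lambda$ is an involution $\iota$ of $M$ without fixed points such that $\iota^*\lambda=-\lambda$. It satisfies $\iota\circ\phi^t=\phi^{-t}\circ\iota$.

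\begin{definition}
The \emph{normalised entropy} of $\lambda$ is the scale invariant number
\[
\E(\lambda)=\htop(\lambda)^n\,\vol(\lambda),
\]
where $\htop(\lambda)$ is the topological entropy of $\phi^1$. For $f\in C^\infty(M)$ put $\lambda_\epsilon=(1+\epsilon f)\lambda$. An Anosov form $\lambda$ is \emph{critical} if the derivative of $\E(\lambda_\epsilon)$ at $\epsilon=0$ vanishes for every $f$. Its \emph{Hessian} is then the quadratic form
\[
\mathcal H(f)=\frac1n\,\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}\log\E(\lambda_\epsilon).
\]
\end{definition}

For an Anosov form, $\htop$ is the exponential growth rate of the number of periodic orbits as a function of the period. So $\E$, like the systolic ratio, compares periods with volume.

\begin{theorem}\label{thm_main}
Let $\lambda$ be an Anosov contact form and let $U\subset M$ be a non-empty open set. There exists $f\in C_c^\infty(U)$ such that
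\[
\E\big((1+\epsilon f)\lambda\big)<\E(\lambda)\qquad\text{for all small }\epsilon>0.
\]
If $\lambda$ is critical, then $C_c^\infty(U)$ contains subspaces of every finite dimension on which $\mathcal H$ is negative definite, and others on which it is positive definite. If $\iota$ is a reversal of $\lambda$ and $\iota(U)=U$, then all these functions can be chosen $\iota$-invariant.
\end{theorem}

Let $Q$ be a closed connected manifold of dimension $n\geq2$. Finsler metrics $F$ on $Q$ are smooth and strongly convex, and $F$ is reversible if $F(-v)=F(v)$. The geodesic flow of $F$ is the Reeb flow of the canonical form on the unit cosphere bundle. The Holmes--Thompson volume $\Vol(F)$ is the contact volume of this form divided by $n!\,\omega_n$, where $\omega_n$ is the volume of the Euclidean unit ball. For Riemannian metrics it is the usual volume. We denote by $\hvol(F)$ the exponential growth rate of balls in the universal cover.

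Katok~\cite{katok} for $n=2$, and Besson, Courtois and Gallot~\cite{BCG} for $n\geq3$, proved the following. If $g_0$ is a locally symmetric metric of negative curvature on $Q$, then
\begin{equation}\label{ineq_BCG}
\hvol(F)^n\,\Vol(F)\geq\hvol(g_0)^n\,\Vol(g_0)
\end{equation}
for every \emph{Riemannian} metric $F$ on $Q$.

\begin{corollary}\label{cor_finsler}
Let $g$ be a Riemannian metric of negative curvature on $Q$. There are reversible Finsler metrics $F$ of negative flag curvature, arbitrarily $C^\infty$-close to $g$, such that
\[
\Vol(F)=\Vol(g)\qquad\text{and}\qquad\hvol(F)\leq\htop(F)<\htop(g)=\hvol(g).
\]
In particular, \eqref{ineq_BCG} fails for reversible Finsler metrics on every closed locally symmetric space of negative curvature.
\end{corollary}

On a surface the right-hand side of~\eqref{ineq_BCG} equals $2\pi|\chi(Q)|$. The next statement shows by how much the Finsler problem differs.

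\begin{theorem}\label{thm_surfaces}
Let $Q$ be a closed orientable surface of genus at least two. Let $c(Q)$ be the infimum of $\hvol(F)^2\,\Vol(F)/|\chi(Q)|$ over all Finsler metrics, and let $c_{\rm rev}(Q)$ be the infimum over the reversible ones. Then
\[
c(Q)\geq\frac{27}{2\pi}\approx4.297,\qquad
5.093\approx\frac{16}{\pi}\leq c_{\rm rev}(Q)\leq\frac{20}{\pi}\Big(\log\frac{3+\sqrt5}{2}\Big)^2\approx5.897.
\]
\end{theorem}

We turn to the tools. Let $\lambda$ be Anosov and $f\in C^\infty(M)$. Define a section $Y_f$ of $\xi$ by $d\lambda(Y_f,\cdot)|_\xi=df|_\xi$, and split it as $Y_f=Y_f^u+Y_f^s$. For an invariant probability measure $\mu$ set
\begin{equation}\label{def_B}
B_\mu(f)=2\int_0^\infty\!\!\int_M d\lambda\big(Y_f^u(\phi^tp),\,d\phi^t\,Y_f^s(p)\big)\,d\mu(p)\,dt.
\end{equation}
The integral converges because $d\phi^t$ contracts $E^s$ exponentially. Let $P$ be the topological pressure of $\phi^t$, and put $\sigma^2(f)=\frac{d^2}{dt^2}\big|_{t=0}P(tf)$. A periodic orbit $\gamma$ of period $T$ carries an invariant probability measure $\mu_\gamma$. It persists for $\lambda_\epsilon$, with a period that we call $T_\epsilon$. Primes denote derivatives with respect to $\epsilon$ at $\epsilon=0$.

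\begin{lemma}[Second variation lemma]\label{lem_second}
Let $\lambda$ be Anosov, with $h=\htop(\lambda)$.
\begin{itemize}
\item[(a)] Every periodic orbit $\gamma$ satisfies
\[
T'=T\int f\,d\mu_\gamma,\qquad T''=T\,B_{\mu_\gamma}(f).
\]
\item[(b)] The function $h_\epsilon=\htop(\lambda_\epsilon)$ is $C^2$ near $\epsilon=0$, and
\[
(\log h_\epsilon)'=-\int f\,dm,\qquad
(\log h_\epsilon)''=h\,\sigma^2(f)+\Big(\int f\,dm\Big)^2-B_m(f).
\]
\end{itemize}
\end{lemma}

Among these terms only $B$ involves derivatives of $f$. It therefore dominates for rapidly oscillating $f$, and its sign can be prescribed.

\begin{proposition}\label{prop_sign}
Let $\lambda$ be Anosov, let $U$ be a non-empty open set, and fix $k\geq1$ and a sign $\delta\in\{\pm1\}$. There exist $b>0$ and functions $f_{N,1},\dots,f_{N,k}\in C_c^\infty(U)$, $N\geq1$, with the following properties.
\begin{itemize}
\item[(i)] As $N\to\infty$ they tend to zero in $C^\alpha(M)$, for every $\alpha<1$.
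\item[(ii)] For all large $N$ and all $c\in\R^k$ we have
$\delta\,B_{\mu_\lambda}\big(\sum_jc_jf_{N,j}\big)\geq b\,|c|^2$.
\end{itemize}
If $\iota$ is a reversal and $\iota(U)=U$, then the functions can be chosen $\iota$-invariant.
\end{proposition}

\begin{remark}[Relation with linking]
Let $I(\epsilon)$ be the limit of $T_\epsilon/T$ along periodic orbits whose measures converge to $\mu_\lambda$. In the notation of section~\ref{sec_second}, $I(\epsilon)=\int a_\epsilon\,d\mu_\lambda$. The computations there show that $\log I(\epsilon)-\frac1n\log\vol(\lambda_\epsilon)$ has vanishing first derivative and second derivative
\[
B_{\mu_\lambda}(f)-(n-1)\Var_{\mu_\lambda}(f).
\]
By Proposition~\ref{prop_sign} this takes both signs. So at fixed volume the Liouville-typical periodic orbits can be made longer, and they can also be made shorter.

On a homology $3$-sphere the Action-Linking Lemma of~\cite{BHS} suggests reading $I(\epsilon)\vol(\lambda)$ as the linking number of the two Liouville measures. The inequality $I(\epsilon)^2\leq\vol(\lambda_\epsilon)/\vol(\lambda)$ would then be a Cauchy--Schwarz inequality for linking, and we have just seen that neither it nor its reverse holds. This interpretation is not used in the proofs.
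\end{remark}

Our results do not determine any of the infima, and they do not bear on the systolic questions about $S^3$ raised in~\cite{BHS}. We also leave the following open.

\bigskip

\noindent {\sc Question 1.} {\it What is the value of $c_{\rm rev}(Q)$? Is it realised by a polyhedral norm?}

\bigskip

\noindent {\sc Question 2.} {\it For fixed $n\geq3$, does~\eqref{ineq_BCG} fail by a definite factor, independent of the locally symmetric space?}

\bigskip

\noindent {\sc Question 3.} {\it Does~\eqref{ineq_BCG} hold for Finsler metrics if the Busemann--Hausdorff volume is used instead?}

\subsection{Discussion about results on minimal entropy}\label{ssec_discussion}

Verovic~\cite{verovic} showed that real hyperbolic metrics are critical for the Finsler problem, and that locally symmetric metrics of higher rank are not minimal. Boland and Newberger~\cite{BN} extended~\eqref{ineq_BCG} to Finsler metrics of negative flag curvature, at the price of a factor measuring the eccentricity of the unit balls.

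The closest work is~\cite{AASS}. There it is proved that $\E$ has infimum zero on every contact structure, by a construction that is not perturbative. For Finsler metrics, \eqref{ineq_BCG} is proved up to a constant depending on the dimension; on surfaces this gives $c(Q)\geq1$ and $c_{\rm rev}(Q)\geq4$. Whether the constant can be removed is stated there as an open problem, already for surfaces. Corollary~\ref{cor_finsler} shows that it cannot be removed in any dimension. Theorem~\ref{thm_main} shows more: if a smooth Finsler minimiser of $\htop^n\Vol$ exists, then its geodesic flow is not Anosov.

The regularity of entropy under perturbation is due to Katok, Knieper, Pollicott and Weiss~\cite{KKPW}, and its first derivative to Katok, Knieper and Weiss~\cite{KKW}. Second derivatives along Riemannian deformations were computed by Pollicott~\cite{pollicott} and Flaminio~\cite{flaminio}, and Lemma~\ref{lem_second}(b) follows their thermodynamic method. The new point is Proposition~\ref{prop_sign}. It uses functions that oscillate in an arbitrary direction of the contact plane. Finsler deformations allow this, whereas a Riemannian deformation is quadratic on each fibre.

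The lower bounds in Theorem~\ref{thm_surfaces} combine Gromov's smoothing method~\cite{gromov} with Mahler's device of sliding the vertices of a polygon. The upper bound views a square complex as a Finsler surface, as in Cossarini's thesis~\cite{cossarini}.

\section{Proof of the Second Variation Lemma}\label{sec_second}

Fix $f$ and write $Y=Y_f$. Let $X_\epsilon$ be the Reeb vector field of $\lambda_\epsilon$, which is Anosov for small $\epsilon$.

\subsection{Periods}

For $w\in\xi$ we have
\begin{equation}\label{eq_dflambda}
d(f\lambda)(w,X)=df(w).
\end{equation}
Differentiating $i_{X_\epsilon}d\lambda_\epsilon=0$ gives $d\lambda(X',w)=df(w)$ for $w\in\xi$. Hence $Y$ is the component of $X'$ in $\xi$. Define a continuous section of $\xi$ by
\begin{equation}\label{def_J}
J(p)=\int_0^\infty d\phi^t\,Y^s(\phi^{-t}p)\,dt-\int_0^\infty d\phi^{-t}\,Y^u(\phi^tp)\,dt.
\end{equation}
Along every orbit it solves $L_XJ=Y$. It is the only bounded solution in $\xi$, since by hyperbolicity the homogeneous equation has no non-zero bounded solution there.

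Let $\gamma$ be a periodic orbit, parametrised by the flow. It is non-degenerate, so it continues to a smooth family of closed orbits $c_\epsilon:\R/T\Z\to M$ of $X_\epsilon$, with $c_0=\gamma$. We choose the parametrisations so that $c'$ is a section of $\xi$. The curve $c_\epsilon$ is tangent to $X_\epsilon$. Linearising this condition and projecting to $\xi$ gives $L_Xc'=Y$. Since $c'$ is periodic, $c'=J$ along $\gamma$.

Now $T_\epsilon=\int_{c_\epsilon}\lambda_\epsilon$, and $c_\epsilon$ is a critical point of the action of $\lambda_\epsilon$. Hence, for all small $\epsilon$,
\[
\frac{dT_\epsilon}{d\epsilon}=\int_{c_\epsilon}f\lambda.
\]
At $\epsilon=0$ this is the first formula in (a). Differentiating once more and using~\eqref{eq_dflambda},
\[
T''=\int_0^Td(f\lambda)(J,X)\,dt=\int_0^Tdf(J)\,dt.
\]

It remains to average the continuous function $df(J)=d\lambda(Y,J)$. As $E^u$ and $E^s$ are Lagrangian,
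\[
d\lambda(Y,J)=d\lambda(Y^u,J^s)+d\lambda(Y^s,J^u).
\]
Insert~\eqref{def_J} and integrate against an invariant measure $\mu$. By invariance of $\mu$ and of $d\lambda$, each of the two terms contributes $\frac12B_\mu(f)$. Thus
\begin{equation}\label{eq_average}
\int df(J)\,d\mu=B_\mu(f)\qquad\text{for every invariant probability measure }\mu.
\end{equation}
Taking $\mu=\mu_\gamma$ proves (a).

\subsection{Entropy}

We use three known facts about the mixing Anosov flow $\phi^t$.
\begin{itemize}
\item[(F1)] (Structural stability with parameters~\cite{LMM,KKPW}.) There are $\alpha\in(0,1)$ and a $C^2$ curve $\epsilon\mapsto a_\epsilon\in C^\alpha(M)$ of positive functions, with $a_0=1$, such that the flow of $X_\epsilon$ is topologically conjugate to the time change of $\phi^t$ with generator $X/a_\epsilon$. In particular $T_\epsilon=\int_\gamma a_\epsilon\,dt$ for every periodic orbit, and $h_\epsilon$ is the unique solution of $P(-h_\epsilon a_\epsilon)=0$.
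\item[(F2)] (Pressure~\cite{PP}.) The function $P$ is real analytic on $C^\alpha(M)$, and its differential at $0$ is integration against $m$. In particular $\sigma^2$ is a continuous quadratic form on $C^\alpha(M)$.
\item[(F3)] (Sigmund~\cite{sigmund}.) The measures $\mu_\gamma$ are dense among the invariant probability measures.
\end{itemize}

By (a), (F1) and~\eqref{eq_average}, the function $a'$ has the same integral as $f$ over every periodic orbit. Likewise $a''$ has the same integrals as $df(J)$. By (F3),
\begin{equation}\label{eq_a}
\int a'\,d\mu=\int f\,d\mu,\qquad\int a''\,d\mu=B_\mu(f)
\end{equation}
for every invariant probability measure $\mu$. The variational principle then gives $P(ta')=P(tf)$, so $\sigma^2(a')=\sigma^2(f)$.

Adding a constant to a potential adds the same constant to its pressure. So the derivatives of $P$ at the constant $-h$ agree with those at $0$, and $\sigma^2$ is unchanged by adding constants. By (F2) and the implicit function theorem, $h_\epsilon$ is $C^2$. Write $\bar f=\int f\,dm$. Differentiating $P(-h_\epsilon a_\epsilon)=0$ once and twice, and using~\eqref{eq_a}, we find
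\[
h'=-h\bar f,\qquad h^2\sigma^2(f)-h''-2h'\bar f-hB_m(f)=0.
\]
These are the formulas in (b). \qed

\section{Proof of Theorem~\ref{thm_main}}\label{sec_main}

\subsection{Proof of Proposition~\ref{prop_sign}}

Fix a Riemannian metric on $M$, and let $\|\cdot\|$ be the norm of $L^2(\mu_\lambda)$. For a continuous section $Z$ of $\xi$ and $t\geq0$ put
\[
q_t(Z)=2\int_Md\lambda\big(Z^u(\phi^tp),\,d\phi^t\,Z^s(p)\big)\,d\mu_\lambda(p),
\]
so that $B_{\mu_\lambda}(f)=\int_0^\infty q_t(Y_f)\,dt$. The contraction of $E^s$ and the Cauchy--Schwarz inequality give constants $C,\kappa>0$, depending only on the flow and the metric, with
\begin{equation}\label{est_tail}
|q_t(Z)|\leq Ce^{-\kappa t}\|Z\|^2.
\end{equation}
In particular $\int_0^\infty q_t\,dt$ is a continuous quadratic form on $L^2$.

\medskip\noindent{\bf Flow boxes.}
There are only countably many periodic orbits, so we can choose non-periodic points $p_1,\dots,p_k\in U$ on distinct orbits. Choose small discs $D_j\ni p_j$ of dimension $2n-2$ transverse to $X$, and $r>0$, such that $(t,z)\mapsto\phi^t(z)$ embeds the boxes $[-r,r]\times D_j$ disjointly in $U$. In the $j$-th box
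\[
\lambda=dt+\beta_j,\qquad\lambda\wedge(d\lambda)^{n-1}=dt\wedge\Omega_j^{n-1},
\]
where $\beta_j$ is a $1$-form on $D_j$ and $\Omega_j=d\beta_j$ is symplectic.

Projection along $X$ identifies $\xi$ with $TD_j$ symplectically. In this identification $d\phi^t$ is the identity inside the box. So $E^u$ and $E^s$ become continuous transverse Lagrangian subbundles of $TD_j$, independent of $t$.

Choose $e^u\in E^u$ and $e^s\in E^s$ at $p_j$ with $\Omega_j(e^u,e^s)=2\delta$. Take coordinates on $D_j$ centred at $p_j$, and let $\ell_j$ be the linear function whose differential at $p_j$ is $\Omega_j(e^u+e^s,\cdot)$. Define a vector field $v_j$ on $D_j$ by $\Omega_j(v_j,\cdot)=d\ell_j$. After shrinking $D_j$,
\begin{equation}\label{est_sign}
\delta\,\Omega_j(v_j^u,v_j^s)\geq1\qquad\text{on }D_j.
\end{equation}
Fix a non-zero smooth function $\psi\geq0$ supported in $(-r,r)$.

\medskip\noindent{\bf Test functions.}
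Let $\tau\geq2r$ be a large number, to be fixed below. The orbits of the $p_j$ are distinct and non-periodic. Hence there are smaller discs $D_j'\ni p_j$ such that $(t,z)\mapsto\phi^t(z)$ embeds the long boxes $[-r-\tau,r+\tau]\times D_j'$ disjointly in $M$. Choose $0\neq\eta_j\in C_c^\infty(D_j')$, and define in the $j$-th box
\[
f_{N,j}=\frac1N\,\psi(t)\,\eta_j(z)\cos(N\ell_j(z)),\qquad
Z_{N,j}=-\psi(t)\,\eta_j(z)\sin(N\ell_j(z))\,v_j(z),
\]
both extended by zero. The $C^\alpha$ norm of $f_{N,j}$ is $O(N^{\alpha-1})$, which proves (i). In $df_{N,j}$ every term is $O(1/N)$ except the one in which the cosine is differentiated. Therefore
\begin{equation}\label{est_Y}
Y_{f_{N,j}}=Z_{N,j}+O(1/N)\qquad\text{uniformly on }M.
\end{equation}

\medskip\noindent{\bf The estimate.}
Let $c\in\R^k$ and $Z=\sum_jc_jZ_{N,j}$. Suppose $0\leq t\leq\tau$ and both $p$ and $\phi^tp$ lie in the support of $Z$. Then they lie in the same box and have the same coordinate $z$. Since $2\iint_{t_1<t_2}\psi(t_1)\psi(t_2)\,dt_1dt_2=(\int\psi)^2$, we get
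\[
\int_0^\tau q_t(Z)\,dt=\frac{(\int\psi)^2}{\vol(\lambda)}\sum_jc_j^2\int_{D_j}\eta_j^2\,\sin^2(N\ell_j)\,\Omega_j(v_j^u,v_j^s)\,\Omega_j^{n-1}.
\]
On the other hand, $\|Z\|^2$ is bounded above and below by positive multiples of
\[
\sum_jc_j^2\int_{D_j}\eta_j^2\,\sin^2(N\ell_j)\,\Omega_j^{n-1},
\]
with constants that depend on $\psi$ and the $v_j$, but not on $\tau$, $\eta_j$ or $N$. With~\eqref{est_sign} this gives $b_0>0$, also independent of $\tau$, $\eta_j$ and $N$, such that
\[
\delta\int_0^\tau q_t(Z)\,dt\geq b_0\|Z\|^2.
\]
Now fix $\tau$ so large that $Ce^{-\kappa\tau}/\kappa\leq b_0/2$, and then fix the $\eta_j$. By~\eqref{est_tail},
\[
\delta\int_0^\infty q_t(Z)\,dt\geq\frac{b_0}2\|Z\|^2.
\]
The functions $\sin^2(N\ell_j)$ tend weakly to $\frac12$. So there is $b_1>0$ with $\|Z\|^2\geq b_1|c|^2$ for large $N$. By~\eqref{est_Y}, replacing $Z$ by $Y_f$, where $f=\sum_jc_jf_{N,j}$, changes the left-hand side by $O(|c|^2/N)$. This proves (ii).

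\medskip\noindent{\bf Reversals.}
No orbit is invariant under $\iota$. Indeed, if $\iota p=\phi^tp$ then $\phi^{t/2}p$ is a fixed point of $\iota$. So we can choose the $p_j$ so that the $2k$ points $p_j,\iota p_j$ lie on distinct orbits. We can then require that the long boxes and their images under $\iota$ be pairwise disjoint.

Use the functions $f_{N,j}+f_{N,j}\circ\iota$. We have $Y_{f\circ\iota}=-\iota_*Y_f$. The map $\iota$ preserves $\mu_\lambda$, reverses time, exchanges $E^u$ with $E^s$, and changes the sign of $d\lambda$. It follows that $q_t(\iota_*Z)=q_t(Z)$. So for $t\leq\tau$ each new box contributes as much as the old one, and there are no cross terms. For $t\geq\tau$ we use~\eqref{est_tail} as before. \qed

\subsection{Conclusion}

We have $\vol(\lambda_\epsilon)=\vol(\lambda)\int(1+\epsilon f)^n\,d\mu_\lambda$. By Lemma~\ref{lem_second},
\[
\frac1n\big(\log\E(\lambda_\epsilon)\big)'=\int f\,d\mu_\lambda-\int f\,dm.
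\]
Thus $\lambda$ is critical exactly when $m=\mu_\lambda$.

Suppose first that $m\neq\mu_\lambda$. Both measures are ergodic, so they are mutually singular, and both give positive mass to $U$. Hence their restrictions to $U$ differ, and some $f\in C^\infty_c(U)$ satisfies $\int f\,dm>\int f\,d\mu_\lambda$. This $f$ decreases $\E$ to first order. A reversal preserves $\mu_\lambda$, and it preserves $m$ by uniqueness. So $f+f\circ\iota$ also decreases $\E$.

Suppose now that $m=\mu_\lambda$. Then
\[
\frac1n\big(\log\vol(\lambda_\epsilon)\big)''=(n-1)\int f^2\,d\mu_\lambda-n\Big(\int f\,d\mu_\lambda\Big)^2.
\]
Adding the second formula of Lemma~\ref{lem_second}(b), we obtain
\begin{equation}\label{eq_hessian}
\mathcal H(f)=h\,\sigma^2(f)+(n-1)\Var_{\mu_\lambda}(f)-B_{\mu_\lambda}(f).
\end{equation}
Take $f=\sum_jc_jf_{N,j}$ as in Proposition~\ref{prop_sign}. By (i) and (F2), the first two terms are $o(1)|c|^2$ as $N\to\infty$. By (ii),
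\[
\delta\,\mathcal H(f)\leq-\frac b2\,|c|^2\qquad\text{for large }N.
\]
So the $f_{N,j}$ span a $k$-dimensional space on which $\mathcal H$ is definite of sign $-\delta$. For $\delta=1$, any non-zero $f$ in this space makes $\epsilon=0$ a strict local maximum of $\E(\lambda_\epsilon)$. This proves Theorem~\ref{thm_main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor_finsler}]
Let $M$ be the unit cosphere bundle of $g$ with its canonical contact form $\lambda$. This form is Anosov, and $\iota(p)=-p$ is a reversal. Let $f$ be an even function given by Theorem~\ref{thm_main}. For small $\epsilon$ the function
\begin{equation}\label{def_finsler}
F_\epsilon^*(p)=\frac{|p|}{1+\epsilon f(p/|p|)}
\end{equation}
is the dual of a reversible Finsler metric $F_\epsilon$. As $\epsilon\to0$ it converges smoothly to $g$, so its flag curvature is negative for small $\epsilon$. Radial projection identifies the canonical form on $\{F^*_\epsilon=1\}$ with $(1+\epsilon f)\lambda$. Therefore
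\[
\htop(F_\epsilon)^n\Vol(F_\epsilon)<\htop(g)^n\Vol(g)
\]
for small $\epsilon>0$. Rescale $F_\epsilon$ so that the two volumes agree.

Finally, $\hvol\leq\htop$ holds for all Finsler metrics, with equality for Riemannian metrics of negative curvature. This is Manning's theorem~\cite{manning}; the Finsler case is in~\cite[Appendix]{AASS}.
\end{proof}

\section{Surfaces}\label{sec_surfaces}

Let $Q$ be a closed orientable surface of genus at least two, and write $\chi=\chi(Q)$. If $K_x\subset T_x^*Q$ is the unit codisc of $F$, then in local coordinates the Holmes--Thompson area element is $\pi^{-1}|K_x|\,dx$.

\subsection{The upper bound in Theorem~\ref{thm_surfaces}}

By the theorem of Edmonds, Ewing and Kulkarni on regular tessellations~\cite{EEK}, $Q$ can be tiled by $5|\chi|$ squares with five around each vertex. Make each of them a Euclidean unit square. This defines a conformal structure on $Q$, with flat coordinate $w=z^{5/4}$ near each vertex. The $\ell^1$ norm
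\[
F_0=|{\rm Re}\,dw|+|{\rm Im}\,dw|
\]
is a continuous field of seminorms on $TQ$, degenerate only at the vertices. Its codisc in flat coordinates is $[-1,1]^2$, so $\Vol(F_0)=20|\chi|/\pi$. Approximating in charts and using a partition of unity, we find reversible Finsler metrics $F\geq F_0$ that converge uniformly to $F_0$. Their volumes converge to $\Vol(F_0)$.

The $1$-skeleton of the lifted tiling is the Cayley graph of the group generated by the reflections in the sides of a right-angled pentagon. The growth series of this group is $(1+t)^2/(1-3t+t^2)$; see~\cite[Chapter~17]{davis}. So the number of vertices of word length at most $R$ is $O\big((\frac{3+\sqrt5}2)^R\big)$.

Around each square the word length takes the values $j,j+1,j+2,j+1$ for some $j$. It therefore extends to a function that is affine on each square, with differential $(\pm1,\pm1)$. This function is $1$-Lipschitz for $F_0$, hence also for $F$. So an $F$-ball of radius $R$ about the base vertex contains only vertices of word length at most $R$. We conclude that $\hvol(F)\leq\log\frac{3+\sqrt5}2$, which gives the upper bound. \qed

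\subsection{The lower bounds in Theorem~\ref{thm_surfaces}}

\begin{lemma}\label{lem_triangle}
Let $\nu$ be a probability measure on a planar convex body $K$, and let $A$ be the expected area of the triangle spanned by three independent $\nu$-distributed points. Then $A\leq\frac29|K|$. If $K$ is centrally symmetric, then $A\leq\frac3{16}|K|$.
\end{lemma}

\begin{proof}
Enlarging $K$ slightly, we may assume that it is a polygon, symmetric in the second case. The area of a triangle is convex in each of its vertices. So $A$ does not decrease if each point is replaced by a random vertex of $K$ having that point as barycentre. Thus we may assume that $\nu$ is carried by the vertices.

Suppose that $K$ has at least four vertices. Slide one of them, with its mass, parallel to the line through its two neighbours. In the symmetric case suppose that $K$ has at least six vertices, and slide the opposite vertex symmetrically. The polygon stays convex, with constant area, on a compact interval of parameters. At each end of this interval it has fewer vertices. All points move parallel to one line, so the signed area of each triangle is affine in the parameter. Hence $A$ is convex, and it attains its maximum at one of the ends.

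Repeating these two steps, we reduce to a triangle, respectively a parallelogram, with masses $\nu_i$ at the vertices. For a triangle, $A=6\nu_1\nu_2\nu_3|K|\leq\frac29|K|$. For a parallelogram, $A=3|K|\sum_{i<j<l}\nu_i\nu_j\nu_l\leq\frac3{16}|K|$.
\end{proof}

Let $F$ be a Finsler metric, and let $d$ be its distance on the universal cover $\widetilde Q$. Put $G=\pi_1(Q)$, fix $x_0\in\widetilde Q$, and let $s>\hvol(F)$. Define an equivariant family of probability vectors on $G$ by
\[
u_g(x)=\frac{e^{-s\,d(x,gx_0)}}{\sum_{g'}e^{-s\,d(x,g'x_0)}}.
\]
At almost every $x$, minus the differential of $d(\cdot,gx_0)$ is a covector $p_g\in K_x$, and
\[
du_g=s\,u_g\,(p_g-\bar p),\qquad\text{where }\bar p=\sum_gu_gp_g.
\]

Choose an auxiliary hyperbolic metric on $Q$. Let $\theta(g_0,g_1,g_2)$ be the signed area of the hyperbolic triangle with vertices $g_ix_0$. This is an alternating invariant cocycle with $|\theta|\leq\pi$, and it takes the value $2\pi|\chi|$ on the fundamental class. Consider the invariant $2$-form
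\[
\Theta=\sum_{g_0,g_1,g_2}\theta(g_0,g_1,g_2)\,u_{g_0}\,du_{g_1}\wedge du_{g_2}.
\]
It is the pull-back under $u$ of the Whitney form of $\theta$ on the simplex with vertex set $G$. Hence $\int_Q\Theta=2\pi|\chi|$, as in~\cite[\S2.4]{gromov}. This identity is standard when $u$ is Lipschitz and has locally finitely many non-zero components. Our $u$ is a limit of such maps, obtained by normalising the weights $\max(e^{-sd}-e^{-sR},0)$. As $R\to\infty$ they converge in $\ell^1$ together with their differentials, because $s>\hvol(F)$.

Averaging over cyclic permutations of $(g_0,g_1,g_2)$ eliminates $\bar p$:
\[
\Theta=\frac{s^2}3\sum\theta(g_0,g_1,g_2)\,u_{g_0}u_{g_1}u_{g_2}\,(p_{g_1}-p_{g_0})\wedge(p_{g_2}-p_{g_0}).
\]
In local coordinates the last factor is twice the signed area of the triangle with vertices $p_{g_i}$, times $dx$. Put $a=\frac29$, or $a=\frac3{16}$ if $F$ is reversible. Lemma~\ref{lem_triangle} gives $|\Theta|\leq\frac{2\pi}3s^2a\,|K_x|\,dx$. Integrating,
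\[
2\pi|\chi|\leq\frac{2\pi^2}3\,a\,s^2\,\Vol(F).
\]
Letting $s\to\hvol(F)$ we get $\hvol(F)^2\Vol(F)\geq3|\chi|/(\pi a)$, which yields both lower bounds. \qed

\subsection{Holomorphic differentials}

On a hyperbolic surface the Hessian can be evaluated exactly in certain directions. Let $M$ be the unit tangent bundle, identified with the unit cosphere bundle. Then $h=1$ and $m=\mu_\lambda$.

\begin{proposition}\label{prop_differentials}
Let $\varphi\neq0$ be a holomorphic $k$-differential on $Q$, $k\geq1$, and let $f(v)={\rm Re}\,\varphi(v,\dots,v)$. Then $\sigma^2(f)>0$ and
\[
\mathcal H(f)=-\frac{(k-2)(k+1)}2\,\sigma^2(f).
\]
\end{proposition}

Thus for every $k\geq3$ and all small $\epsilon\neq0$, formula~\eqref{def_finsler} defines a real analytic Finsler metric that violates Katok's inequality. It is reversible when $k$ is even. The value $0$ at $k=2$ reflects the fact that $\E$ is constant on Teichm\"uller space.

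\begin{proof}
Let $X,H,V$ be the standard frame of $M$, with $[V,X]=H$, $[V,H]=-X$ and $[X,H]=-V$. Put $W_\pm=(H\pm V)/\sqrt2$. Then
\[
d\phi^tW_\pm=e^{\pm t}W_\pm,\qquad[W_+,W_-]=-X,\qquad d\lambda(W_+,W_-)=1.
\]
It follows that $Y_f^u=(W_-f)W_+$ and $Y_f^s=-(W_+f)W_-$. Write $\langle\cdot,\cdot\rangle$ for the product of $L^2(\mu_\lambda)$. Since $W_-(f\circ\phi^t)=e^{-t}(W_-f)\circ\phi^t$, an integration by parts in~\eqref{def_B} gives
\[
B_{\mu_\lambda}(f)=\int_0^\infty\langle f\circ\phi^t,\,2W_-W_+f\rangle\,dt.
\]
The Casimir operator is $X^2+H^2-V^2=X^2-X+2W_-W_+$.

The differential $\varphi$ is a lowest weight vector of a discrete series representation of $PSL_2(\R)$. So the Casimir operator acts on $f$ by the scalar $k(k-1)$, the mean of $f$ is zero, and the correlation function is
\[
\rho(t)=\langle f\circ\phi^t,f\rangle=\|f\|^2\cosh(t/2)^{-2k}.
\]
The second derivative of pressure is the asymptotic variance~\cite{PP}, so $\sigma^2(f)=\int_\R\rho\,dt>0$. Variances of this kind also appear in~\cite{LW}. We obtain
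\[
B_{\mu_\lambda}(f)=\int_0^\infty\big(k(k-1)\rho-\ddot\rho-\dot\rho\big)\,dt=\frac{k(k-1)}2\,\sigma^2(f)+\|f\|^2.
\]
Substituting into~\eqref{eq_hessian} with $n=2$ gives the claim.
\end{proof}

\end{document}
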